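\documentclass[11pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm,a4wide,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\newtheorem{notation}[thm]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\epsilon}
\newcommand{\red}{\mathrm{red}}
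\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Lie}{Lie}

\title{Modality, the $\mu$-constant stratum and Newton diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\mu$-constant stratum of a Newton non-degenerate function of any number $n\geq 3$ of complex variables whose Newton polyhedron is simple and sufficiently dilated. Up to a smooth factor of explicit dimension, it is the reduced deformation space of a toric pair attached to the polyhedron. For these polyhedra this expresses the number of moduli in terms of the Newton diagram, and decides when the stratum is spanned by the monomials on or above the diagram; both questions go back to Arnold. We then show that these strata are universal already in four variables: every reduced singularity defined over $\Q$ occurs on one of them, up to a smooth factor and arbitrarily near the non-degenerate function.
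\end{abstract}

\maketitle

\section{Introduction}

By Kushnirenko's theorem \cite{Kou}, the Milnor number $\mu$ does not change while a function moves among the non-degenerate functions with a fixed convenient Newton diagram. Wall \cite{Wall} found a second sufficient condition, and Mondal \cite{Mon} characterized exactly the functions whose Milnor number is minimal for their diagram. A deformation may, however, acquire monomials below the diagram, and cease to be non-degenerate, while $\mu$ stays the same. All deformations of $f$ with constant Milnor number are recorded by the {\em $\mu$-constant stratum} $S_\mu(f)$ in the base of the miniversal unfolding of $f$. Its dimension is the {\em modality}, or number of moduli, of $f$ \cite{Gab}. Arnold asked for its description in terms of the Newton diagram \cite[Problems 1975-1 and 1975-6]{Arn}.

\begin{problem}\label{arnold}
Let $f$ be non-degenerate with Newton diagram $\Gamma$.
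\begin{enumerate}[label=(\alph*)]
\item Express the number of moduli of $f$ in terms of $\Gamma$.
\item Is $S_\mu(f)$ the linear space spanned by the {\em upper} monomials, i.e.\ those on or above $\Gamma$? Is it at least smooth?
\end{enumerate}
\end{problem}

The stratum is spanned by upper monomials for homogeneous functions (Gabrielov and Kushnirenko \cite{GK}) and for quasihomogeneous functions (Varchenko \cite{Var2}). In two variables it is always smooth (Wahl \cite{Wahl}), and for non-degenerate functions it is described by the Newton polygon; see \cite{BMP}. In more variables the following was known.
\begin{enumerate}[label=(\roman*)]
\item Non-degenerate surface singularities can have equisingular deformations below the diagram. Altmann \cite{Alt} computed these to first order by toric methods. See \cite[\S5.7]{Ker} for the resulting questions on modality.
\item Leyton-\'Alvarez, Mourtada and Spivakovsky \cite{LMS} analysed the $\mu$-constant deformations {\em all} of whose members are non-degenerate.
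\item The stratum can be singular (Luengo \cite{Lue}; see also Vassiliev and Serganova \cite{VS}). Stevens \cite{St1,St2} studied Luengo's example by making it non-degenerate after adding variables, so smoothness cannot be expected for all non-degenerate functions.
\end{enumerate}
We know of no earlier description of the whole stratum for a general class of diagrams with several facets in arbitrary dimension.

\subsection{Main results}
We work over $\C$ with right equivalence, and $S_\mu(f)$ carries its reduced structure.

\subsubsection{Structure of the stratum}
A convenient diagram $\Gamma$ defines a toric modification $X\to\C^n$ with exceptional divisor $E$. Let $K_\Gamma$ be the formal semiuniversal space of locally trivial deformations of the pair $(X,E)$. It depends only on the normal fan of the Newton polyhedron.

\begin{thm}[A special case of Theorem \ref{main}]
Let $\Gamma_0\subset\R^n$, $n\geq3$, be a convenient diagram whose Newton polyhedron is simple, and let $\Gamma=k\Gamma_0$ with $k$ sufficiently large. For every non-degenerate $f$ with diagram $\Gamma$, the completion of $S_\mu(f)$ is the product of $(K_\Gamma)_\red$ and a smooth germ, whose dimension is an explicit count of lattice points.
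\end{thm}

Nothing is assumed about the deformed functions except that $\mu$ is constant. The theorem solves Problem \ref{arnold} for these diagrams: it gives the modality, and a necessary and sufficient combinatorial condition for the stratum to be spanned by upper monomials (Corollary \ref{modality}). The precise hypotheses on $\Gamma$ are in Definitions \ref{transversal} and \ref{wide}. We do not determine the stratum for diagrams which violate them.

\subsubsection{Universality in four variables}
For $n=3$ the space $K_\Gamma$ is smooth. For $n=4$ we compute it for a family of diagrams indexed by planar graphs (Theorem \ref{grid}), and obtain a form of Murphy's law in the sense of Vakil \cite{Vak}.

\begin{thm}[Corollary \ref{murphy}]
Let $V$ be a reduced affine scheme of finite type over $\Q$ and let $n\geq4$. There is a convenient non-degenerate $f$ in $n$ variables such that the germ of $V$ at each of its complex points occurs on $S_\mu(f)$, up to a smooth factor, arbitrarily near $f$.
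\end{thm}

\subsection{Idea of proof}
\subsubsection{}
Deformations of $(X,E)$ together with $f$ give $\mu$-constant families, as in the theories of equisingularity of Wahl \cite{Wahl}, Kawamata \cite{Kaw1} and Altmann \cite{Alt}. The main work is the converse: to deform $X$ knowing only that a family $F(x,t)$ has constant $\mu$. We do so one power of $t$ at a time. Multiplication by $\p F/\p t$ raises the $V$-filtration by one modulo the Jacobian ideal; this is the observation behind the study of tangent cones by Varchenko and Chmutov \cite{VC}. We show that the $V$-filtration agrees with the Newton filtration of the deformation of $X$ constructed so far. For a large diagram the partial derivatives have no syzygies of small degree, and this allows us to extract local vector fields on $X$. Integrating them gives the next order, as in the $T^1$-lifting method of Ran and Kawamata \cite{Kaw2}.

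\subsubsection{}
The tangent and obstruction spaces of $K_\Gamma$ are sums of cohomology groups of polyhedral sets, one for each monomial vector field. This is parallel to the theory of complete toric varieties, where obstructed and reducible deformation spaces were found by Ilten and Turo \cite{IT} and Ilten and Robins \cite{IR}. We construct fans in which only three vector fields contribute. They span a Heisenberg algebra, so that a deformation amounts to a configuration of points and lines in a plane.

\subsection{Organization}
Section \ref{examples} contains examples and Section \ref{notations} the notation. The results are stated in Section \ref{statements} and proved in Sections \ref{proof1} and \ref{proof2}. Appendix \ref{appendix} contains the toric cohomology computations.

\section{Examples of $\mu$-constant strata}\label{examples}

\begin{example}
Let $\Gamma_0$ be the diagram of $x_1^8+x_1^4x_2^2+x_1^2x_2^4+x_2^8+x_1^5x_3+x_2^5x_3+x_3^6$. Its facets have normals $(1,2,3)$, $(1,1,1)$, $(2,1,3)$. Each of the fields $x_1\p/\p x_3$ and $x_2\p/\p x_3$ has negative weight for the first and third normals, and weight zero for the second, which separates them. One checks that these are the only contributions to $h^1(\Gamma_0)$ in \eqref{hp} below. Hence for $k\gg0$ a non-degenerate function with diagram $k\Gamma_0$ has exactly two moduli which do not come from upper monomials. They rotate independently the distinguished tangent lines of the projectivized tangent cone at $(1:0:0)$ and $(0:1:0)$.
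\end{example}

\begin{example}
Apply Theorem \ref{grid} to the boundary of one square, and to the union of the boundaries of two adjacent squares. We obtain non-degenerate functions of four variables whose strata are smooth germs times
\[
\{yz=0\}\subset\C^2\qquad\text{and}\qquad\{yz_1=yz_2=0\}\subset\C^3 .
\]
Thus the stratum can be reducible, and its components can have different dimensions.
\end{example}

\section{Notations, conventions and remarks}\label{notations}

Let $n\geq3$, $\cO:=\C\{x_1,\dots,x_n\}$, $L:=\cO[1/(x_1\cdots x_n)]$ and $\p_i:=\p/\p x_i$. Let $\Omega^p$ be the module of germs of holomorphic $p$-forms. Throughout, $\Gamma$ is a convenient Newton diagram, i.e.\ one which meets each coordinate axis. A function $f\in\cO$ with diagram $\Gamma$ is {\em non-degenerate} if for each face $\delta$ of $\Gamma$ the face polynomial $f_\delta$ has no critical point in $(\C^*)^n$.

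Choose monomials $g_1,\dots,g_\mu$ forming a basis of $\cO/(\p_1f,\dots,\p_nf)$. Then $S_\mu(f)\subset(\C^\mu,0)$ is the set of $\lambda$ for which $f+\sum\lambda_jg_j$ has only one critical point near the origin, with critical value zero.

\begin{notation}
Let $\Sigma$ be the normal fan of the Newton polyhedron; it subdivides $\R^n_{\geq0}$. Its rays are the coordinate rays $e_1,\dots,e_n$ and the {\em inner} rays, which lie in the open orthant. The letter $\ell$ always denotes an inner ray, regarded as the linear form equal to $1$ on the corresponding facet $\delta_\ell$ of $\Gamma$. A cone is {\em inner} if all its rays are inner.
\end{notation}

\begin{defn}\label{transversal}
$\Gamma$ is {\em transversal} if, whenever a cone $\sigma\in\Sigma$ contains $e_i$, the other rays of $\sigma$ span a face of $\sigma$. This holds if the Newton polyhedron is simple, i.e.\ if $\Sigma$ is simplicial. For transversal $\Gamma$, the union of the cones containing $e_i$ (the {\em star} of $e_i$) has the form $\{w: w_i\geq p_i(w')\}$. Here $w'$ is $w$ without its $i$-th coordinate, and $p_i$ is piecewise linear. The graph of $p_i$ is the {\em link} of $e_i$.
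\end{defn}

Assume from now on that $\Gamma$ is transversal. A {\em test cone} is a non-zero inner cone, or a cone of $\Sigma$ spanned by two rays $\ell,e_j$. A {\em test point} for it is a point $m_\sigma\in\Z^n_{>0}$ which lies in $\cone(\delta_\ell)$ for every $\ell\in\sigma$, and whose $j$-th coordinate is $1$ if $e_j\in\sigma$. The number $\beta_\sigma:=\ell(m_\sigma)$ is independent of $\ell\in\sigma$.

Test points exist. The face of $\Gamma$ dual to a non-zero inner cone lies in no coordinate hyperplane. If $\ell,e_j$ span a cone, then $\cone(\delta_\ell)$ has a facet in $\{m_j=0\}$, and we add $e_j$ to a lattice point deep inside that facet.

\begin{defn}\label{wide}
$\Gamma$ is {\em wide} if test points can be chosen so that, with $\kappa:=2\max_\sigma\beta_\sigma$, for every $\ell$ the set
\[
M_\ell:=\{m\in\Z^n:\ 0\leq\ell(m)\leq\kappa,\ \ \rho(m)\geq0\text{ for each ray $\rho$ sharing a cone with }\ell\}
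\]
has a lattice translate contained in $\cone(\delta_\ell)\cap\{\ell<1\}$.
\end{defn}

\begin{lemma}\label{dilate}
If $\Gamma$ is transversal, then $k\Gamma$ is transversal and wide for all large integers $k$.
\end{lemma}

\begin{proof}
The set $M_\ell$ is finite, since the cones containing $\ell$ form a neighbourhood of $\ell$. So it has a lattice translate in $\cone(\delta_\ell)$. Dilation divides $\ell$ and $\kappa$ by $k$, and leaves $\Sigma$, the test points, $M_\ell$ and $\cone(\delta_\ell)$ unchanged.
\end{proof}

\begin{notation}
Expand forms and vector fields with coefficients in $L$ in the bases formed from $dx_i/x_i$ and $x_i\p_i$. The {\em order} $\ell(\omega)$ is the minimum of $\ell$ on the exponents which occur in $\omega$. We call $\omega$ {\em $\sigma$-regular} if it has no pole along $x_j=0$ for any $e_j\in\sigma$. Define
\begin{align*}
\cM(\sigma)&:=\{\sigma\text{-regular vector fields}\},\\
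\cT(\sigma)&:=\{\xi\in\cM(\sigma):\ \ell(\xi)\geq0\text{ for all }\ell\in\sigma\},\\
\cN^{p,\beta}(\sigma)&:=\{\sigma\text{-regular $p$-forms }\omega:\ \ell(\omega)\geq\beta\text{ for all }\ell\in\sigma\}.
\end{align*}
These are the sections of sheaves on the affine charts of the toric variety $X$ of $\Sigma$, after base change to $\cO$. In particular $\cT=T_X(-\log E)$. Cohomology means \v Cech cohomology for these charts. The letter $A$ denotes a local Artin $\C$-algebra with maximal ideal $\mm_A$, and $A_k:=\C[t]/(t^k)$.
\end{notation}

\section{The $\mu$-constant stratum}\label{statements}

\subsection{Structure and modality}

\begin{defn}
$K_\Gamma$ is the hull, in the sense of Schlessinger \cite{Sch}, of the functor $\cK(A):=H^1(\exp(\cT\otimes\mm_A))$ of locally trivial deformations of $(X,E)$.
\end{defn}

Its tangent space is $H^1(\cT)$, and its obstructions lie in $H^2(\cT)$. To a vector field $x^m\p_i$, where $x^m$ is a Laurent monomial in the variables other than $x_i$, attach the set
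\[
V_{i,m}:=\{w'\in\R^{n-1}_{\geq0}:\ p_i(w')>\langle m,w'\rangle\}.
\]
By Lemma \ref{cohT}, for $p\geq1$,
\begin{equation}\label{hp}
h^p(\Gamma):=\dim H^p(\cT)=\sum_{i,m}\dim\tilde H^{p-1}(V_{i,m};\C).
\end{equation}
Let $\nu(\Gamma)$ be Kushnirenko's Newton number, so that $\mu(f)=\nu(\Gamma)$ for non-degenerate $f$. Put
\begin{align*}
n_0(\Gamma)&:=\#\{m\in\Z^n_{\geq0}:\ \ell(m)<1\text{ for some }\ell\},\\
n_1(\Gamma)&:=\#\{(i,m):\ 1\leq i\leq n,\ m\in\Z^n_{\geq0},\ \ell(m)<\ell(e_i)\text{ for some }\ell\},\\
d(\Gamma)&:=\nu(\Gamma)-n_0(\Gamma)+n_1(\Gamma).
\end{align*}

\begin{thm}[Structure of the stratum]\label{main}
Let $\Gamma$ be transversal and wide, and let $f$ be non-degenerate with diagram $\Gamma$. Then, with hats denoting completion at the origin,
\[
\widehat{S_\mu(f)}\ \cong\ (K_\Gamma)_\red\times\widehat{\C^{d(\Gamma)}} .
\]
Moreover $d(\Gamma)$ is the dimension of the span of the upper monomials in the Milnor algebra of $f$.
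\end{thm}

\begin{proof}
See Section \ref{proofmain}.
\end{proof}

\begin{cor}[Modality]\label{modality}
Under the hypotheses of Theorem \ref{main}:
\begin{enumerate}
\item The modality of $f$ is $d(\Gamma)+\dim K_\Gamma$.
\item If $H^1(V_{i,m};\C)=0$ for all $i,m$, which always holds for $n=3$, then $S_\mu(f)$ is smooth of dimension $d(\Gamma)+h^1(\Gamma)$.
\item Let the basis $g_1,\dots,g_\mu$ include $d(\Gamma)$ upper monomials. Then $S_\mu(f)$ is the corresponding coordinate subspace if and only if every $V_{i,m}$ is connected or empty.
\end{enumerate}
\end{cor}

\begin{proof}
Assertion (1) follows from \cite{Gab}, and (2) from \eqref{hp}; for $n=3$ each $V_{i,m}$ is a cone over a union of intervals. The subspace in (3) lies in $S_\mu(f)$ because non-degeneracy is an open condition. If $h^1(\Gamma)=0$, then $S_\mu(f)$ is smooth of dimension $d(\Gamma)$, so it equals this subspace. Otherwise some non-zero class in $H^1(\cT)$ is a cocycle $(c_{\sigma\tau}x^m\p_i)$ with constants $c_{\sigma\tau}$. These fields commute, so $\exp(tc_{\sigma\tau}x^m\p_i)$ is a cocycle over $\C[[t]]$. Hence $\dim K_\Gamma>0$.
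\end{proof}

\subsection{Universality}
Consider the square grid with vertices $(i,j)$, $0\leq i\leq P$, $0\leq j\leq Q$. Its {\em cell} $(i,j)$ is $[i-1,i]\times[j-1,j]$. Let $G$ be a subgraph containing all the vertices. Define $W_G\subset\C^{P+Q}$ by the equations
\begin{equation}\label{area}
\sum_{\text{cells }(i,j)\text{ enclosed by }\gamma}y_iz_j=0,\qquad\gamma\text{ a simple cycle of }G.
\end{equation}

\begin{thm}\label{grid}
For every $G$ there are a convenient diagram $\Gamma\subset\R^4$ and an integer $r$ such that $S_\mu(f)\cong((W_G)_\red\times\C^r,0)$ for every non-degenerate $f$ with diagram $\Gamma$.
\end{thm}

\begin{cor}[Murphy's law]\label{murphy}
Let $V$ be a reduced affine scheme of finite type over $\Q$ and let $n\geq4$. There are a convenient non-degenerate $f$ in $n$ variables and an integer $r$ with the following property. For every $v\in V(\C)$, each neighbourhood of the origin in $S_\mu(f)$ contains a point at which the germ of $S_\mu(f)$ is isomorphic to $(V(\C)\times\C^r,(v,0))$.
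\end{cor}

Both are proved in Section \ref{proof2}.

\section{Proof of the structure theorem}\label{proof1}

In this section $\Gamma$ and $f$ are as in Theorem \ref{main}, and test points are fixed as in Definition \ref{wide}.

\subsection{Preparatory results}
Elements of $\exp(\cM(\sigma)\otimes\mm_A)$ act on forms and vector fields over $L\otimes A$, and preserve $\tau$-regularity for every face $\tau$ of $\sigma$. Those of $\exp(\cT(\sigma)\otimes\mm_A)$ also preserve the orders $\ell\in\sigma$.

\begin{defn}
A {\em frame} over $A$ is a family $\vp=(\vp_\sigma)_{\sigma\in\Sigma}$ with
\[
\vp_\sigma\in\exp(\cM(\sigma)\otimes\mm_A),\qquad\vp_\sigma^{-1}\vp_\tau\in\exp(\cT(\sigma\cap\tau)\otimes\mm_A).
\]
Put $\ell_\vp(\omega):=\ell(\vp_\sigma^{-1}\omega)$ for any $\sigma\ni\ell$, and $\ord_\vp:=\min_\ell\ell_\vp$. Write $\Omega^p_A:=\Omega^p\otimes A$ and
\[
N^\beta\Omega^p_A:=\{\omega\in\Omega^p_A:\ \ord_\vp\omega\geq\beta\}.
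\]
The frame is {\em adapted} to a lift $F\in\cO\otimes A$ of $f$ if $\ord_\vp F\geq1$. A {\em $\vp$-field} is a family $\theta_\sigma\in\cM(\sigma)\otimes A$ with $\ell_\vp(\theta_\sigma-\theta_\tau)\geq0$ for $\ell\in\sigma\cap\tau$. It {\em absorbs} $h\in\cO\otimes A$ if $\ell_\vp(h+\theta_\sigma F)\geq1$ whenever $\ell\in\sigma$.
\end{defn}

For $A=\C$, $N^\beta$ is the usual Newton filtration. The orders $\ell_\vp$ are superadditive under products and contractions, and $d$ does not decrease them.

\begin{lemma}\label{basic}
Let $\vp$ be a frame over $A$ adapted to $F$, let $\beta>0$ and $p\in\{0,n-1,n\}$.
\begin{enumerate}
\item For each quotient $A'$ of $A$, the map $N^\beta\Omega^p_A\to N^\beta\Omega^p_{A'}$ is surjective.
\item $\ord_\vp\geq0$ on $\Omega^{n-1}_A$ and on $\Omega^n_A$.
\item For a $\vp$-field $\theta$ and $\omega\in N^\beta\Omega^n_A$, there is $\eta\in\Omega^{n-1}_A$ with $\ell_\vp(\eta-\iota_{\theta_\sigma}\omega)\geq\beta$ whenever $\ell\in\sigma$.
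\item There is $\beta_0$, depending only on $f$, such that $N^\beta\Omega^n_A=dF\wedge N^{\beta-1}\Omega^{n-1}_A$ for $\beta\geq\beta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\sigma\mapsto\vp_\sigma(\cN^{p,\beta}(\sigma)\otimes A)$ has global sections $N^\beta\Omega^p_A$. It is an iterated extension of copies of $\cN^{p,\beta}$, and so is the kernel of its reduction to $A'$. Both have $H^1=0$ by Lemma \ref{cohN}. This gives (1). Assertion (2) follows from (1) and Nakayama's lemma, since $N^\beta\Omega^p=\Omega^p$ for $p>0$ and small $\beta$.

For (3), the differences of the forms $\iota_{\theta_\sigma}\omega$ are a cocycle of the above sheaf with $p=n-1$, hence a coboundary. The corrected forms glue to a form which is $\sigma$-regular for every $\sigma$, hence holomorphic.

For (4), first let $A=\C$. By non-degeneracy, the graded ring of the Newton filtration on $\cO$ is finite over the subring generated by the classes of the $x_i\p_if$ \cite{Kou}. The graded module of $\Omega^n$ is an ideal in this ring. So for large $\beta$ the equality holds modulo forms of arbitrarily high order, and therefore exactly, by Nakayama's lemma. The general case follows from (1) by induction on the length of $A$.
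\end{proof}

For a test cone $\sigma$, choose a lift $\omega_\sigma\in N^{\beta_\sigma}\Omega^n_A$ of $x^{m_\sigma}\,dx_1/x_1\wedge\dots\wedge dx_n/x_n$. This monomial form generates $\cN^{n,\beta_\sigma}(\sigma)$ over the ring $\cN^{0,0}(\sigma)$, so $\vp_\sigma^{-1}\omega_\sigma$ differs from it by a unit of $\cN^{0,0}(\sigma)\otimes A$. Consequently, for $\ell\in\sigma$, multiplying by $\omega_\sigma$ or contracting with it raises $\ell_\vp$ by exactly $\beta_\sigma$. Also, a vector field $\theta$ is $\sigma$-regular if and only if $\iota_\theta\omega_\sigma$ is.

The next lemma is the only place where wideness is used. The order is extended to tensor products in the obvious way, and $dF\wedge$ acts on the second factor.

\begin{lemma}\label{syzygy}
Let $\vp$ be a frame over $A=A_k$ adapted to $F$. Let $\zeta\in(\Omega^n\otimes_\cO\Omega^{n-1})\otimes A$ and $\gamma\leq\kappa$. If $\ell_\vp(dF\wedge\zeta)\geq\gamma+1$, then $\ell_\vp(\zeta)\geq\gamma$.
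\end{lemma}

\begin{proof}
Suppose not. Write $\vp_\ell^{-1}\zeta=\sum t^j\zeta_j$, and take the least $j$ with $\ell(\zeta_j)<\gamma$. The terms of lowest order in the coefficient of $t^j$ in $\vp_\ell^{-1}(dF\wedge\zeta)$ give a relation
\begin{equation}\label{relation}
\sum_ic_i\,x_i\p_if_{\delta_\ell}=0,
\end{equation}
where the $c_i$, not all zero, are up to sign the coefficients of the initial form of $\zeta_j$.

Let $\sigma\ni\ell$. The map $\vp_\sigma^{-1}\vp_\ell$ preserves $\ell$ and is the identity modulo $t$. Hence $\vp_\sigma^{-1}\zeta\equiv t^j\zeta_j$ modulo $t^{j+1}$ and terms of order at least $\gamma$. By $\sigma$-regularity and Lemma \ref{basic}(2), every ray of $\sigma$ is non-negative on the exponents of $\vp_\sigma^{-1}\zeta$. Thus the $c_i$ are supported in $M_\ell$.

Since $\Gamma$ is wide, after multiplication by a monomial \eqref{relation} becomes a relation in the ring $R:=\C[\cone(\delta_\ell)\cap\Z^n]$, graded by $\ell$, with coefficients of degree less than $1$. The elements $x_i\p_if_{\delta_\ell}$ have degree $1$ and form a system of parameters of $R$, by non-degeneracy \cite{Kou}. Since $R$ is Cohen--Macaulay \cite{Hoc}, they form a regular sequence. Their relations are then generated by the Koszul relations, whose coefficients have degree $1$. This is a contradiction.
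\end{proof}

\begin{lemma}\label{absorb}
Let $\vp$ be a frame over $A=A_k$ adapted to $F$.
\begin{enumerate}
\item If a $\vp$-field $\theta$ absorbs $0$, then $\ell_\vp(\theta_\sigma)\geq0$ whenever $\ell\in\sigma$.
\item Suppose that $h\in\cO\otimes A$ satisfies
\begin{equation}\label{shift}
h\cdot N^\beta\Omega^n_A\subset dF\wedge\Omega^{n-1}_A+N^{\beta+1}\Omega^n_A\qquad\text{for all }\beta>0.
\end{equation}
Then some $\vp$-field absorbs $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity $dF\wedge\iota_\theta\omega=(\theta F)\omega$ for $n$-forms $\omega$.

(1) Apply Lemma \ref{basic}(3) to $\omega_\ell$. The resulting $\eta$ has $\ell_\vp(dF\wedge\eta)\geq\beta_\ell+1$. Lemma \ref{syzygy}, with $\zeta=\omega_\ell\otimes\eta$ and $\gamma=2\beta_\ell$, gives $\ell_\vp(\eta)\geq\beta_\ell$. Hence $\ell_\vp(\iota_{\theta_\sigma}\omega_\ell)\geq\beta_\ell$, i.e.\ $\ell_\vp(\theta_\sigma)\geq0$.

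(2) For a test cone $\sigma$, choose $\eta_\sigma\in\Omega^{n-1}_A$ with $\ord_\vp(h\omega_\sigma+dF\wedge\eta_\sigma)\geq\beta_\sigma+1$. Define $\theta_\sigma\in\cM(\sigma)\otimes A$ by $\iota_{\theta_\sigma}\omega_\sigma=\eta_\sigma$. Then $\ell_\vp(h+\theta_\sigma F)\geq1$ for $\ell\in\sigma$. If two test cones $\sigma,\tau$ share $\ell$, then Lemma \ref{syzygy} applies with $\gamma=\beta_\sigma+\beta_\tau$ to
\[
\zeta=\omega_\tau\otimes\eta_\sigma-\omega_\sigma\otimes\eta_\tau=\omega_\tau\otimes\iota_{\theta_\sigma-\theta_\tau}\omega_\sigma,
\]
and gives $\ell_\vp(\theta_\sigma-\theta_\tau)\geq0$.

It remains to define $\theta_\sigma$ for the other cones. If $\sigma$ has no inner ray, put $\theta_\sigma:=0$. Otherwise its inner rays span a face $\sigma^\circ$, by transversality, and $\sigma^\circ$ is a test cone. Let $\theta'$ be the sum of those monomial terms of $\vp_\sigma^{-1}\theta_{\sigma^\circ}$ which have negative order for some $\ell\in\sigma$. Take such a term, such an $\ell$, and any $e_j\in\sigma$. By transversality, $\ell$ and $e_j$ span a face $\tau$ of $\sigma$, which is a test cone. The term occurs also in $\vp_\sigma^{-1}\theta_\tau$, so it has no pole along $x_j=0$. Hence $\theta'$ is $\sigma$-regular, and we put $\theta_\sigma:=\vp_\sigma\theta'$. Now $\ell_\vp(\theta_\sigma-\theta_\ell)\geq0$ whenever $\ell\in\sigma$, so $\theta$ is a $\vp$-field absorbing $h$.
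\end{proof}

\subsection{Families with constant Milnor number}
Let $F\in\C\{x,t\}$ with $F(x,0)=f$. Suppose that each $F(\cdot,t)$ has a critical point at the origin with value $0$ and Milnor number $\mu(f)$. Put $h:=\p_tF$; the operator $d$ is taken with respect to $x$.

We recall some classical facts; see \cite[Part III]{AGV} and \cite[\S7]{GH} for expositions. The cohomology groups of the Milnor fibres $\{F(\cdot,t)=s\}$, $s\neq0$, form a flat bundle. An $n$-form $\omega$ with coefficients in $\C\{x,t\}$ defines a section $\omega/dF$ of it. In a multivalued flat basis, this section has an expansion $\Phi(\omega)$ in the functions $s^{\alpha-1}(\log s)^j$, $\alpha>0$, $0\leq j<n$, with coefficients holomorphic in $t$. Let $V^\beta$ be the space of expansions involving only $\alpha\geq\beta$. Modulo $V^\beta$, the map $\Phi$ takes values in a free $\C\{t\}$-module of finite rank. Let $\p_s^{-1}$ denote termwise integration from $0$ to $s$, so that $\Psi\in V^\beta$ if and only if $\p_s^{-1}\Psi\in V^{\beta+1}$.
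\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} (Gauss--Manin connection.) $\Phi(dF\wedge\eta)=\p_s^{-1}\Phi(d\eta)$, and $\p_s^{-1}\p_t\Phi(\omega)=\p_s^{-1}\Phi(\p_t\omega)-\Phi(h\omega)$.
\item\label{P2} (Varchenko--Khovanskii \cite{VK}, M.~Saito \cite{Sai}.) The $V$-filtration on the Brieskorn lattice of the non-degenerate function $f$ is the Newton filtration. That is, $\omega\in\Omega^n$ satisfies $\Phi(\omega)|_{t=0}\in V^\beta$ if and only if $\omega\in N^\beta\Omega^n+df\wedge d\Omega^{n-2}$.
\item\label{P3} (Varchenko \cite{Var1}.) The spectrum of $F(\cdot,t)$ is independent of $t$. Hence so is the dimension of the space of expansions modulo $V^\beta$ of all germs of $n$-forms, taken with respect to $F(\cdot,t)$.
\end{enumerate}
By \ref{P3}, the rank of the image of $\Phi$ modulo $V^\beta$ is at most the dimension of the space of its values at $t=0$. Therefore this image is a {\em direct summand} of the free module.

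\begin{prop}\label{key}
For every $k$ there is a frame over $A_k$ adapted to $F$ modulo $t^k$.
\end{prop}

\begin{proof}
The trivial frame serves for $k=1$. Given an adapted frame $\vp$ over $A=A_k$, we extend it to $A_{k+1}$. Differentiation $\p_t$ maps objects over $A_k$ to objects over $A_{k-1}$, and
\[
\vp_\sigma\circ\p_t\circ\vp_\sigma^{-1}=\p_t+\Lie_{\theta^0_\sigma},\qquad\theta^0_\sigma\in\cM(\sigma)\otimes A_{k-1}.
\]
Since $\vp_\sigma^{-1}\vp_\tau\in\exp(\cT(\sigma\cap\tau)\otimes\mm_A)$, the family $\theta^0$ is a $\vp$-field over $A_{k-1}$. The displayed operator does not decrease $\ell_\vp$ for $\ell\in\sigma$. Applying it to $F$ shows that $\theta^0$ absorbs $h$ over $A_{k-1}$. (For $k=1$ these statements are empty.)

\smallskip
{\em Step 1: if $\omega\in N^\beta\Omega^n_A$, $\beta>0$, then $\Phi(\omega)\in V^\beta$ modulo $t^k$.} We use induction on $k$, for all $\beta$ at once. At $t=0$ this is \ref{P2}. Apply Lemma \ref{basic}(3) over $A_{k-1}$ to $\theta^0$ and $\omega$, obtaining $\eta$, and put $r_\sigma:=\eta-\iota_{\theta^0_\sigma}\omega$. Then
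\[
\p_t\omega+d\eta=(\p_t+\Lie_{\theta^0_\sigma})\omega+dr_\sigma,\qquad
h\omega+dF\wedge\eta=(h+\theta^0_\sigma F)\omega+dF\wedge r_\sigma.
\]
So these forms lie in $N^\beta\Omega^n_{A_{k-1}}$ and $N^{\beta+1}\Omega^n_{A_{k-1}}$ respectively. By \ref{P1},
\[
\p_s^{-1}\p_t\Phi(\omega)=\p_s^{-1}\Phi(\p_t\omega+d\eta)-\Phi(h\omega+dF\wedge\eta).
\]
By induction $\p_t\Phi(\omega)\in V^\beta$ modulo $t^{k-1}$, and the assertion follows.

\smallskip
{\em Step 2: if $\Phi(\omega)\in V^\beta$ modulo $t^k$, then $\omega\in N^\beta\Omega^n_A+dF\wedge d\Omega^{n-2}_A$.} By \ref{P2} and Lemma \ref{basic}(1), we can subtract from $\omega$ an element of the right-hand side so that the rest is $t\omega'$. By Step 1 and \ref{P1}, $\Phi(\omega')\in V^\beta$ modulo $t^{k-1}$. Now use induction on $k$.

\smallskip
{\em Step 3: $h$ satisfies \eqref{shift} over $A$.} Lift $\omega\in N^\beta\Omega^n_A$ to a form $\tilde\omega$ with coefficients in $\C\{x,t\}$. By Step 1, $\Phi(\tilde\omega)$ modulo $V^\beta$ is divisible by $t^k$. Since the image of $\Phi$ modulo $V^\beta$ is a direct summand, we can change $\tilde\omega$ by a multiple of $t^k$ so that $\Phi(\tilde\omega)\in V^\beta$. Write $\p_t\tilde\omega=d\eta$. By \ref{P1},
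\[
\Phi(h\tilde\omega-dF\wedge\eta)=-\p_s^{-1}\p_t\Phi(\tilde\omega)\in V^{\beta+1},
\]
and Step 2 gives \eqref{shift}.

\smallskip
{\em Step 4: extension of the frame.} By Lemma \ref{absorb}(2), some $\vp$-field $\theta$ over $A_k$ absorbs $h$. By Lemma \ref{absorb}(1), the reduction of $\theta_\sigma-\theta^0_\sigma$ lies in $\vp_\sigma(\cT(\sigma)\otimes A_{k-1})$. Changing $\theta_\sigma$ by an element of $\vp_\sigma(\cT(\sigma)\otimes A_k)$, we may assume that $\theta\equiv\theta^0$ modulo $t^{k-1}$.

For any Lie algebra $\mathfrak g$ of vector fields, the map $g\mapsto g\p_tg^{-1}-\p_t$ is a bijection from $\exp(\mathfrak g\otimes\mm_{A_{k+1}})$ to $\mathfrak g\otimes A_k$. Indeed, multiplying $g$ by $\exp(t^j\xi)$ changes its value by $-jt^{j-1}\xi$ and higher terms. Let $\vp'_\sigma\in\exp(\cM(\sigma)\otimes\mm_{A_{k+1}})$ correspond to $\theta_\sigma$; it reduces to $\vp_\sigma$. The element $\vp_\sigma'^{-1}\vp'_\tau$ corresponds to $\vp_\sigma^{-1}(\theta_\tau-\theta_\sigma)\in\cT(\sigma\cap\tau)\otimes A_k$. So $\vp'$ is a frame. Finally,
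\[
\p_t(\vp_\sigma'^{-1}F)=\vp_\sigma^{-1}(h+\theta_\sigma F)
\]
has order at least $1$ for each $\ell\in\sigma$. Hence $\vp'$ is adapted to $F$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Let $\Theta$ be the module of holomorphic vector fields. Let $\cD(A)$ be the set of pairs $(\vp,F)$, with $F$ a lift of $f$ and $\vp$ a frame adapted to $F$, modulo
\[
(\vp_\sigma,F)\sim(g\vp_\sigma g_\sigma,\,gF),\qquad g\in\exp(\Theta\otimes\mm_A),\quad g_\sigma\in\exp(\cT(\sigma)\otimes\mm_A).
\]
The cohomology of $\cM$ is that of the tangent sheaf of the punctured spectrum of $\cO$. Since $n\geq3$, we have $H^0(\cM)=\Theta$ and $H^1(\cM)=0$. So every cocycle in $\exp(\cT\otimes\mm_A)$ has the form $\vp_\sigma^{-1}\vp_\tau$, for a frame which is unique up to $\exp(\Theta\otimes\mm_A)$. Thus $\cD$ is the functor of locally trivial deformations of $(X,E)$ together with a lift of the section $f$ of $\cN^{0,1}$. It satisfies Schlessinger's conditions, and so has a hull $Z$.

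\smallskip
{\em The space $Z$.} Let $I:=N^1\cO$, $J:=\Theta f$ and $\Theta_0:=H^0(\cT)$. By Lemma \ref{basic}(1), the forgetful map $\cD\to\cK$ is smooth. The kernel of its tangent map is $I/\Theta_0f$. By Lemma \ref{absorb}(1) for $A=\C$, a field $\xi\in\Theta$ with $\xi f\in I$ lies in $\Theta_0$. Therefore $I\cap J=\Theta_0f$ and $(I+J)/I\cong\Theta/\Theta_0$. It follows that
\[
\dim I/\Theta_0f=\dim(I+J)/J=\mu-\dim\cO/I+\dim\Theta/\Theta_0=d(\Gamma).
\]
This proves the last assertion of the theorem, and shows that $Z\cong K_\Gamma\times\widehat{\C^{d(\Gamma)}}$.

\smallskip
{\em The embedding of $Z$.} The completed base $\widehat{\C^\mu}$ pro-represents the functor of lifts of $f$ modulo $\exp(\Theta\otimes\mm_A)$. Indeed, the vector fields which annihilate a lift $F$ are generated by Koszul relations, so automorphisms of $F$ extend along surjections of Artin rings. Forgetting the frame thus gives a map $Z\to\widehat{\C^\mu}$. A tangent vector in its kernel is represented by $(\exp(t\theta_\sigma),f)$, where $\theta$ absorbs $0$ over $\C$. It vanishes by Lemma \ref{absorb}(1). Hence $Z$ is a closed subscheme of $\widehat{\C^\mu}$. Its $A$-points are exactly the classes of those lifts of $f$ which admit an adapted frame.

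It remains to show that $Z_\red=\widehat{S_\mu(f)}$, i.e.\ that both contain the same formal arcs.

\smallskip
{\em Arcs in $S_\mu(f)$.} Along a convergent arc in $S_\mu(f)$ the unique critical point moves holomorphically, and we translate it to the origin. By Proposition \ref{key} the arc lies in $Z$. Every formal arc in $S_\mu(f)$ agrees to arbitrarily high order with a convergent one \cite{Art}, so it lies in $Z$ too.

\smallskip
{\em Arcs in $Z$.} A formal arc in $Z$ gives a family $F$ over $\C[[t]]$ with compatible adapted frames over all $A_k$. Take $\beta\in(0,1]$ such that $x_1,\dots,x_n\in N^\beta\cO$. By Lemma \ref{basic}(1), the $x_i$ have compatible lifts in $N^\beta\Omega^0_{A_k}$. These generate the ideal $(x_1-c_1,\dots,x_n-c_n)$ for some $c_i\in t\C[[t]]$. By Lemma \ref{basic}(2) and (4), fixed powers of this ideal and of $F$, independent of $k$, lie in the Jacobian ideal of $F$ over $A_k$. So on the relative Milnor algebra, which is free of rank $\mu$ over $\C[[t]]$, multiplication by $x_i$ has characteristic polynomial $(T-c_i)^\mu$, and multiplication by $F$ has characteristic polynomial $T^\mu$. Having characteristic polynomials of this shape is an analytic condition on $\lambda$ which defines the set $S_\mu(f)$. Since $\C[[t]]$ is reduced, the arc lies in $\widehat{S_\mu(f)}$. \qed

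\section{Proof of universality in four variables}\label{proof2}

\subsection{Preparatory results}
Call a rational subdivision of $\R^4_{\geq0}$ {\em good} if it is simplicial and projective, and all its rays other than the $e_i$ lie in the open orthant. A good fan with an inner ray is the normal fan of a simple convenient Newton polyhedron. Star subdivision at a ray in the open orthant preserves goodness. If the ray lies in an inner cone, then the functions $p_i$ do not change.

In particular, we can arrange that no inner cone crosses a given rational hyperplane, without changing the $p_i$. To do so, subdivide successively at the rays where two-dimensional inner cones cross it.

\begin{lemma}\label{raise}
Let $\Sigma$ be good. Let $g\geq0$ be a rational, homogeneous, piecewise linear function on the link of $e_i$. Assume that $g(w+Te_j)=g(w)$ for $T\geq0$ whenever $w$ lies in a cone of the link containing $e_j$. Then there is a good fan in which $p_i$ is replaced by $p_i+g$, and the other $p_j$ are unchanged.
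\end{lemma}

\begin{proof}
By subdividing as above, we make $g$ linear on the inner cones of the link, and hence on all its cones. For each inner ray $v$ of the link with $g(v)>0$, in turn, subdivide at $v+g(v)e_i$. This replaces $v$ by $v+g(v)e_i$ in the link of $e_i$. Each subdivided cone is split into two cones, both of which contain all its rays $e_j$, $j\neq i$. So the other stars do not change.
\end{proof}

\begin{lemma}\label{initial}
There is a good fan whose functions are
\[
p^0_i=2\min_{j\neq i}w_j\quad(i=1,2,3),\qquad p^0_4=\min(2w_1,2w_2,w_3).
\]
\end{lemma}

\begin{proof}
Put $k_{ii}=1$, $k_{43}=1$, and $k_{ij}=2$ otherwise. Then $k_{ji}k_{il}\geq k_{jl}$ for all indices. The Newton polyhedron of $\prod_i\sum_jx_j^{k_{ij}}$ is convenient, with support function $\sum_i\min_jk_{ij}w_j$. By these inequalities, that function is constant on $w+\R_{\geq0}e_i$ exactly when $w_i\geq p^0_i(w')$. So this set is the star of $e_i$, and each maximal cone in it consists of the points above the graph of $p_i^0$ over a subcone of $\R^3_{\geq0}$. Since the cone is convex and $p^0_i$ is concave, $p_i^0$ is linear on that subcone. Hence the diagram is transversal. Star subdivision at all the inner rays makes the fan simplicial, and does not change the stars.
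\end{proof}

\subsection{Construction of the fan}
We use the chart $w_2=1$, write $u:=w_1$, and extend functions by homogeneity. All data are rational. Choose a piecewise linear function $\psi(u)\geq0$ supported in $(1,2)$ which consists of $P+1$ tents with disjoint supports. Let their peaks, all of height $Q+2$, be at $u_0<\dots<u_P$.

In a plane with coordinates $(u,q)$ consider the region
\[
\cP:=\{1<u<2,\ -Q-2<q<\psi(u)\}.
\]
For $0\leq j\leq Q$ let $B_j\subset\cP$ be the graph of $\psi-1-j$ over $[u_0,u_P]$, and put $B:=\bigcup_jB_j$. Draw the grid in $\cP$ as follows. The vertex $(i,j)$ is the point of $B_j$ over $u_i$. The horizontal edges run along the arcs $B_j$. The vertical edges are vertical segments; they lie in $\{q>0\}$. Put
\[
C:=G\cup(B\cap\{q\geq0\}).
\]
Each horizontal edge dips into $\{q<0\}$, so $C$ deformation retracts to $G$. Also $B\cap\{q\geq0\}\subset C$ and $C\cap\{q\leq0\}\subset B$.

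Choose a compact polygon $\cP'\subset\cP$ with $B\cup C$ in its interior. Triangulate it so that $\cP'\cap\{q=0\}$ is a subcomplex, and $B$ and $C$ are full subcomplexes. Define $\chi$ at a vertex $(u,q)$ by the table
\[
\begin{array}{c|cccc}
 & \text{in }B\cap C & \text{in }C\setminus B & \text{in }B\setminus C & \text{elsewhere}\\ \hline
q>0 & 2q & q & & 0\\
q=0 & 1 & & & 0\\
q<0 & -q & & 0 & q
\end{array}
\]
Extend $\chi$ linearly over the triangles, and by $\min(0,q)$ outside $\cP'$. Then $\chi$ is continuous and $\chi\geq\min(0,q)$. The vertices with $\chi>q$ are those of $B$, and the vertices with $\chi>0$ are those of $C$. Hence
\begin{equation}\label{retract}
\{\chi>q\}\text{ deformation retracts to }B,\qquad\{\chi>0\}\text{ deformation retracts to }C.
\end{equation}

Now fix a small rational $\ep>0$, and modify the fan of Lemma \ref{initial} in three steps.
\begin{enumerate}[label=(\roman*)]
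\item Raise $p^0_3$ by
\[
g_3:=\ep\max\bigl(0,\ \psi(u)+2(Q+2)\min(0,w_4-2)\bigr).
\]
On the support of $g_3$ we have $1<u<2$, $w_4\geq3/2$ and $p^0_3=2$. The corresponding points of the link lie outside the stars of $e_1$ and $e_2$. They lie in the star of $e_4$ only for $w_4\geq2$, where $g_3$ is independent of $w_4$. So Lemma \ref{raise} applies.
\item On the link of $e_4$ use the coordinates $(u,q)$, where $w_3=2+\ep q$. Over $\cP$ we have $p^0_4=2+\ep\min(0,q)$. These points of the link lie outside the stars of $e_1$ and $e_2$. They also lie outside the new star of $e_3$: for $q<0$ we have $w_3<2\leq p_3$, and for $q\geq0$ we have $w_4=2$ and $w_3<2+\ep\psi(u)=p_3$. By Lemma \ref{raise} we can therefore raise $p^0_4$ over $\cP'$ to
\[
p_4=2+\ep\chi(u,q).
\]
The part of the new link over $\cP$ is covered by inner cones.
\item Subdivide so that no inner cone crosses any of the hyperplanes $w_3=2w_2$, $w_4=w_3$, $w_4=2w_2$.
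\end{enumerate}
Let $\Sigma$ be the resulting good fan. By Lemma \ref{dilate}, it is the normal fan of a wide transversal diagram $\Gamma$. Put
\[
\xi_1:=x_2^2\p_3,\qquad\xi_2:=x_3\p_4,\qquad\xi_3:=x_2^2\p_4=[\xi_1,\xi_2].
\]
Their sets $V_{i,m}$ are the cones over $\{g_3>0\}$, $\{\chi>q\}$ and $\{\chi>0\}$ respectively.

\begin{lemma}\label{three}
If $\ep$ is small enough, then $V_{i,m}$ is connected or empty for every other field $x^m\p_i$.
\end{lemma}

\begin{proof}
Write $V=V_{i,m}$, and regard $m$ as a linear form. The set $V^0:=\{p^0_i>m\}$ is convex and contained in $V$. It suffices to join each point of $V$ to $V^0$ within $V$. For $i=1,2$ we have $V=V^0$.

Let $i=3$, and use the homogeneous coordinates $w_1,w_2,w_4$. Where $g_3>0$ we have $p_3-m=(2w_2-m)+g_3$. The linear form $2w_2-m$ has a non-zero integer coefficient, and the partial derivatives of $g_3$ are $O(\ep)$. So for small $\ep$, independently of $m$, there is a coordinate direction in which both $p_3-m$ and $2w_2-m$ increase on $\{g_3>0\}$. Move a point of $V$ in that direction. Either it reaches $\{g_3=0\}$, or $2w_2-m$ becomes positive. In both cases it reaches $V^0$.

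Let $i=4$ and $m=(m_1,m_2,j)$. The sets $V$ and $V^0$ agree outside the interior of $\cP'$. On $\cP'$,
\[
p_4-m=\ep(\chi-jq)-m_1u-e,\qquad e:=m_2+2j-2.
\]
Let $\Lambda\geq1$ bound $|\chi|$, $|q|$ and the absolute values of the partial derivatives of $\chi$ on $\cP'$. Assume $\ep(\Lambda+\Lambda^2)<1$. There are three cases.
\begin{itemize}
\item If $m_1\neq0$ or $|j|>\Lambda$, then $p_4-m$ is strictly monotone in $u$ or in $q$ on $\cP'$. Moving in the direction of increase to the boundary of $\cP'$, we reach $V^0$.
\item If $m_1=0$, $|j|\leq\Lambda$ and $e\neq0$, then $p_4-m$ and $p^0_4-m$ both have the sign of $-e$ on $\cP'$. So $V=V^0$.
\item If $m_1=e=0$, then $j\neq0,1$, as these values give $\xi_3$ and $\xi_2$. Each point of $V\cap\cP'=\{\chi>jq\}$ is joined within $V$ to a vertex of its triangle. For $j\geq2$, the table shows that vertices in $V$ have $q\leq0$, while $V^0\supset\cP\cap\{q<0\}$. Since $V$ is open, these vertices are joined to $V^0$. For $j\leq-1$, vertices in $V$ have $q\geq0$, while $V^0\supset\cP\cap\{q>0\}$, and we conclude in the same way. \qedhere
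\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{grid}}
Let $\hh(\sigma)\subset\cT(\sigma)$ be the Lie algebra spanned by those $\xi_i$ which lie in $\cT(\sigma)$. By Lemmas \ref{three} and \ref{cohT}, the inclusion $\hh\subset\cT$ is bijective on $H^1$ and injective on $H^2$. By the standard smoothness criterion, $K_\Gamma$ is the hull of $A\mapsto H^1(\exp(\hh\otimes\mm_A))$. We compute this functor.

Put $H_\sigma:=\exp(\hh(\sigma)\otimes\mm_A)$, and let $H$ be the group of the zero cone; it is the full Heisenberg group. Each cocycle is of the form $\vp_\sigma^{-1}\vp_\tau$ with $\vp_\sigma\in H$. So the functor classifies families of cosets $\vp_\sigma H_\sigma$ which are compatible with passage to faces, modulo left multiplication by $H$.

Identify $H$ with the group of affine maps of a plane, with coefficients in $\mm_A$, generated by horizontal translations, vertical shears and vertical translations. These correspond to $\xi_1,\xi_2,\xi_3$ respectively. The group acts simply transitively on the flags which consist of a line, with slope $b$ and intercept $c$, and a point on it, with abscissa $a$ and ordinate $c'=ab+c$. Here $a,b,c\in\mm_A$. Call $\xi_i$ {\em bad} on $\sigma$ if $\xi_i\notin\hh(\sigma)$. This happens exactly when $\xi_i$ has negative weight on some inner ray of $\sigma$. If $\xi_3$ is bad, then so is $\xi_1$ or $\xi_2$. A coset of $H_\sigma$ is described by the following coordinates:
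\[
a\text{ if $\xi_1$ is bad;}\qquad b\text{ if $\xi_2$ is bad;}\qquad c\text{ if $\xi_2,\xi_3$ are bad;}\qquad c'\text{ if $\xi_1,\xi_3$ are bad.}
\]

Regard $\Sigma$ as a simplicial complex, and let $U_i$ be the full subcomplex on the rays where $\xi_i$ is bad. A compatible family of cosets then consists of
\begin{itemize}
\item locally constant functions $a$ on $U_1$ and $b$ on $U_2$, and
\item a value $\gamma(v)$ at each vertex $v$ of $U_3$, standing for $c$ if $v\in U_2$ and for $c'$ otherwise.
\end{itemize}
These are subject to one condition for each edge $vv'$ of $U_3$:
\begin{equation}\label{edge}
\gamma(v)-\gamma(v')=\begin{cases}a(v)b(v')&\text{if }v\notin U_2,\ v'\in U_2,\\ 0&\text{if both or neither lie in }U_2.\end{cases}
\end{equation}
Indeed, these conditions say that the data on the rays of each cone come from a single flag. The coset of that flag is unique, because $H_\sigma$ is the intersection of the groups of the rays of $\sigma$.

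By Lemma \ref{cohT}, $U_i$ is homotopy equivalent to the set $V_{i',m}$ attached to $\xi_i$. So $U_1$ has one component for each tent of $\psi$. By \eqref{retract}, $U_2$ has one component for each arc $B_j$, and $U_3$ has the homology of $G$. Call the values of $a$ and $b$ on these components $a_0,\dots,a_P$ and $b_0,\dots,b_Q$. For given $a$ and $b$, the equations \eqref{edge} are solvable on each simplex. They are therefore solvable globally if and only if $\gamma$ returns to its initial value when continued around each cycle of $G$.

Follow such a cycle in the link of $e_4$, through the smallest cones containing its points. These cones are inner. By step (iii), $\xi_i$ is bad on the smallest cone containing a point exactly when its weight at that point is negative. The three weights are $-\ep q$, $\ep(q-\chi)$ and $-\ep\chi$.

The part of $\cP\cap\{q>0\}$ under the $i$-th tent is connected. Its closure contains the point $(u_i,1,2+\ep(Q+2),2)$, which lies on the link of $e_3$ over the $i$-th component of $\{g_3>0\}$. So $a=a_i$ there. Along a vertical edge, $\xi_1$ and $\xi_3$ are bad, so $c'$ is constant. Along a horizontal edge from $(i-1,j)$ to $(i,j)$, the fields $\xi_2$ and $\xi_3$ are bad. So $b=b_j$ and $c$ are constant along it, and the values of $c'$ at its ends differ by $b_j(a_i-a_{i-1})$. The total change around a simple cycle is therefore
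\[
\pm\sum_{\text{enclosed cells }(i,j)}(a_i-a_{i-1})(b_j-b_{j-1}).
\]

At the vertex $(0,0)$ all three fields are bad. We use the action of $H$ to normalize the flag there to $a=b=c=0$. The remaining parameters are $y_i:=a_i-a_{i-1}$ and $z_j:=b_j-b_{j-1}$, subject to \eqref{area}, and one free constant for each other component of $G$. Hence $K_\Gamma$ is the completion of the product of $W_G$ and an affine space. Theorem \ref{main} now gives the required isomorphism for completions. Analytic germs with isomorphic completions are isomorphic \cite{Art}. \qed

\subsection{Proof of Corollary \ref{murphy}}
Adding squares of new variables preserves convenience, non-degeneracy and $S_\mu$. So we may take $n=4$. Since $W_G$ is a cone, by Theorem \ref{grid} it suffices to find $G$ such that $W_G$ has a Zariski open subset isomorphic to the product of $V$ and a torus.

As in the usual proofs of universality theorems (see \cite{Vak}), first break integral equations of $V$ into single operations. Introduce a variable $y_0$ standing for $1$, and variables for all intermediate results, their negatives and their copies. Then $V\times\C^*$ is the locus $y_0\neq0$ in a system of equations of the forms
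\[
\sum_{i\in S}y_i=0\qquad\text{and}\qquad y_0y_k=y_iy_j\quad(0,i,j,k\text{ distinct}).
\]
Replace each equation of the first form by $\sum_{i\in S}y_iz=0$, with a new variable $z$. Replace each equation of the second form by
\[
y_iz+y_0z'=0,\qquad y_kz+y_jz'=0,
\]
with new variables $z,z'$. Where $y_0$ and all the variables $z$ are non-zero, the solutions form the product of $V$ and a torus. After numbering the new variables, the equations read
\begin{equation}\label{once}
\sum_{(i,j)\in T_k}y_iz_j=0,
\end{equation}
where the finite sets $T_k\subset\Z^2$ are pairwise disjoint.

Choose pairwise disjoint closed discs $D_k\subset\R^2$ with $D_k\cap\Z^2=T_k$, for instance by thickening disjoint arcs. We may take them to be unions of cells of a fine square grid whose lines avoid $\Z^2$. Take a large rectangle of this grid with all the $D_k$ in its interior. Give the variable $y_i$ to the column containing the abscissa $i$, and $z_j$ to the row containing the ordinate $j$. Call the other rows and columns {\em auxiliary}. Add one more column on the right and one more row on top, with variables $y_*$ and $z_*$.

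Let the edges of $G$ be those on the boundaries of the $D_k$, of the cells where an auxiliary column meets the new row, and of the cells where an auxiliary row meets the new column. These discs and cells are the bounded faces of $G$, so their equations define $W_G$. Where $y_*z_*\neq0$, the equations of the cells say that all auxiliary variables vanish. The equations of the $D_k$ then become \eqref{once}. This gives the required open subset. \qed

\appendix
\section{Cohomology on the fan}\label{appendix}

Let $\phi$ be a function on $\R^n_{\geq0}$ which is linear on the cones of $\Sigma$. Put $\C_\phi(\sigma):=\C$ if $\phi\geq0$ on $\sigma$, and $\C_\phi(\sigma):=0$ otherwise. The standard toric computation \cite[\S3.5]{Ful} gives
\begin{equation}\label{fulton}
H^p(\C_\phi)\cong\tilde H^{p-1}(\{\phi<0\};\C),\qquad p\geq1.
\end{equation}
In particular these groups vanish if $\phi$ is convex. The sheaves $\cN^{p,\beta}$ and $\cT$ come from coherent sheaves on $X$ by the flat base change $\C[x]\to\cO$. Their higher cohomology is supported at the origin, so it can be computed with Laurent polynomials, one monomial at a time.

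\begin{lemma}\label{cohN}
$H^1(\cN^{p,\beta})=0$ for $\beta>0$.
\end{lemma}

\begin{proof}
Let $J\subset\{1,\dots,n\}$, with indicator vector $e_J$. The form $x^m\bigwedge_{j\in J}dx_j/x_j$ lies in $\cN^{p,\beta}(\sigma)$ if and only if $\ell(m)\geq\beta$ for $\ell\in\sigma$, and $m_j\geq(e_J)_j$ for $e_j\in\sigma$. Take $\beta'>0$ slightly smaller than $\beta$, and $0<\ep\ll\beta-\beta'$. Then this condition says that
\[
\phi(w):=\langle m-\ep e_J,w\rangle-\beta'\min_{v\in\Gamma}\langle v,w\rangle
\]
is non-negative on $\sigma$. The function $\phi$ is convex, so \eqref{fulton} applies.
\end{proof}

\begin{lemma}\label{cohT}
If $\Gamma$ is transversal, then $H^p(\cT)\cong\bigoplus_{i,m}\tilde H^{p-1}(V_{i,m};\C)$ for $p\geq1$, where the summand $(i,m)$ comes from the field $x^m\p_i$. If $\Sigma$ is simplicial, then $V_{i,m}$ is homotopy equivalent to the full subcomplex on the rays $\rho$ with $x^m\p_i\notin\cT(\rho)$.
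\end{lemma}

\begin{proof}
A field $x^vx_i\p_i$ with $v_i\neq-1$ lies in $\cT(\sigma)$ if and only if the linear function $\langle v,\cdot\rangle$ is non-negative on $\sigma$. So it contributes nothing. The remaining monomial fields are the $x^m\p_i$ with $x^m$ free of $x_i$. For such a field put
\[
\phi(w):=\langle m,w'\rangle-\min(w_i,p_i(w')).
\]
This function is linear on each cone. Its value is $0$ at $e_i$, $m_j$ at $e_j$ for $j\neq i$, and $\ell(x^m\p_i)$ at an inner ray $\ell$. So the field lies in $\cT(\sigma)$ exactly when $\phi\geq0$ on $\sigma$. The set $\{\phi<0\}$ deformation retracts, parallel to $e_i$, onto the graph of $p_i$ over $V_{i,m}$. The first assertion follows from \eqref{fulton}. In the simplicial case $\{\phi<0\}$ also retracts, within each cone, onto the full subcomplex on the rays where $\phi<0$.
\end{proof}

\end{document}
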